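\documentclass[a4paper]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lt}{\mathfrak{t}}
\newcommand{\lk}{\mathfrak{k}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eu}{\operatorname{eu}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\quot}{/\negmedspace/}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

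\begin{abstract}
We extend the McBreen--Shenfeld presentation of the equivariant quantum cohomology of hypertoric varieties to hyperk\"ahler quotients by nonabelian groups, under hypotheses which can be met for every Nakajima quiver variety. The presentation holds over the polynomial ring of equivariant parameters, at every quantum parameter outside an explicit discriminant.
\end{abstract}

\title{Quantum Cohomology of Nonabelian Hyperk\"ahler Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\noindent
This paper gives a presentation of the quantum cohomology ring of the hyperk\"ahler quotient of a symplectic vector space by a connected reductive group $G$. If $G$ is a torus, the quotient is a hypertoric variety. The main nonabelian examples are Nakajima quiver varieties, among them cotangent bundles of Grassmannians and Hilbert schemes of points in the plane.

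For a smooth hypertoric variety, McBreen and Shenfeld \cite{MS} found one binomial relation for each circuit of the associated hyperplane arrangement, and proved that these relations define the ring. They raised the problem of relating the quantum cohomology of a nonabelian quotient to that of the quotient by a maximal torus. In classical equivariant cohomology this had been done by Hausel and Proudfoot \cite{HP}, following \cite{ES, Martin}: one takes Weyl invariants and divides by the annihilator of a class built from the roots. We show that the same recipe computes quantum cohomology, once the arrangement is enlarged by one hyperplane for each positive root.

\vspace{4mm}

\noindent
The statements require some notation. Let $M$ be a symplectic representation of $G$, with moment map $\mu:M\to\g^*$, and let $\theta$ be a character of $G$. Put
\[
Z=\mu^{-1}(0),\qquad X=Z\quot_{\!\theta}\,G .
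\]
Let $A$ be a torus which acts on $M$, commutes with $G$, contains the dilations of $M$, and scales the symplectic form by a weight $\hbar$. Fix a maximal torus $T\le G$ with Weyl group $W$, and let $\cP$ be the polynomial ring $H^\bullet_{T\times A}(pt)$. The roots $\alpha$ of $G$ and the weights $\chi$ of $M$ are linear elements of $\cP$. Weights are counted with multiplicity, and they come in pairs $\chi,\hbar-\chi$. We assume the following.
\begin{enumerate}
\item[(H1)] No hyperplane of $\lt^*$ spanned by weights and roots contains $\theta$. The semistable locus $Z^{ss}$ is nonempty, and $G$ acts freely on it.
\item[(H2)] The map $\mu$ is flat.
\item[(H3)] The Kirwan map $\kappa:\cP^W\to H^\bullet_A(X)$ is surjective.
\end{enumerate}
Smooth hypertoric varieties satisfy these conditions, and every Nakajima quiver variety can be written as a quotient which satisfies them (section \ref{secquiver}).

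Call a primitive cocharacter $\beta$ of $T$ a \emph{circuit} if $\theta(\beta)>0$ and $\beta$ is orthogonal to one of the hyperplanes in (H1). The quantum parameter is $q^\beta=e^{2\pi i\eta(\beta)}$, where $\eta\in(\lt^*)^W$. We say that $q$ is \emph{regular} if
\[
q^\beta\ne\epsilon(\beta):=\prod_{\chi(\beta)>0}(-1)^{\chi(\beta)}\qquad\text{for every circuit }\beta .
\]
Suppose first that the weights and roots form a \emph{unimodular} system, meaning that each basis of $\lt^*$ chosen among them generates the character lattice. This is always so for quivers. Let $R_q$ be the quotient of $\cP$ by the relations
\begin{equation}
\label{relations}
\prod_{\chi(\beta)>0}\chi\prod_{\alpha(\beta)>0}(\alpha-\hbar)
\;=\;q^\beta\prod_{\chi(\beta)>0}(\hbar-\chi)\prod_{\alpha(\beta)>0}(\alpha+\hbar),
\end{equation}
one for each circuit $\beta$. Without unimodularity, $R_q$ is defined by a version of these relations with fractional exponents; see sections \ref{secfractional} and \ref{secenlarged}. Finally, set
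\[
\Delta=\prod_{\alpha>0}\alpha,\qquad e=\Delta\prod_{\alpha}(\hbar+\alpha).
\]

\begin{theorem}
\label{thmmain}
Assume \textup{(H1)--(H3)}. The structure constants of the small $A$-equivariant quantum cohomology of $X$ are rational functions of $q$ with no poles at regular $q$. For every regular $q$ there is an isomorphism of graded $H^\bullet_A(pt)$-algebras
\[
\kappa_q:\ \cP^W\big/\{f\ :\ ef=0\text{ in }R_q\}\ \overset{\sim}{\longrightarrow}\ QH^\bullet_A(X)_q ,
\]
and $\kappa_q(f)\equiv\kappa(f)$ modulo $\hbar$.
\end{theorem}

\noindent
When $G=T$ there are no roots, $e=1$, and this is the presentation of \cite[Theorem 1.1]{MS}. Hypothesis (H3) is necessary, since it follows from the conclusion by Nakayama's lemma.

The ring $R_q$ comes from the Lawrence toric orbifold $\LL$ obtained as the GIT quotient by $T$ of
\[
N=M\oplus(\g/\lt)\otimes\hbar^{-1}.
\]
Below we construct an explicit isomorphism $\kappa_\LL$ from $R_q$ to the orbifold cohomology $H^\bullet_A(\LL)$. Write $[f]$ for the classical class on $\LL$ defined by $f\in\cP$. Our second result determines $\kappa_q$, and with it all structure constants of $X$, by finite linear algebra.

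\begin{theorem}
\label{thmiota}
Assume \textup{(H1)--(H3)}. The formula $\iota(\kappa(f))=[ef]$ defines an injective map $\iota:H^\bullet_A(X)\to H^\bullet_A(\LL)$. For every regular $q$ and every $f\in\cP^W$,
\[
\iota(\kappa_q(f))=\kappa_\LL(ef).
\]
\end{theorem}

\vspace{4mm}

\noindent
Where none of their factors vanishes, the relations (\ref{relations}) are the Bethe equations, which Nekrasov and Shatashvili \cite{NS} predicted to govern quantum cohomology. For quiver varieties, Maulik and Okounkov \cite{MO} computed quantum multiplication by divisors. Cotangent bundles of partial flag varieties are treated in \cite{GRTV}, and Bethe equations are obtained in quasimap $K$-theory in \cite{PSZ, KPSZ, AO}. The closest earlier result we know is that of Z.~Zhou \cite{ZZ}. He describes the Bethe algebra of a nonabelian quotient in quasimap $K$-theory by abelianization, assuming that the fixed points are isolated and that $q$ is a formal variable. More recently, a specialization of the quasimap $D$-module has been described for the Jordan quiver and for ADE quivers with minuscule framing \cite{DKK}.

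Theorem \ref{thmmain} concerns the ring defined by stable maps. It needs no condition on the fixed points, inverts no equivariant parameter, and holds at every regular $q$. It also says which degenerate solutions of the Bethe equations, those with some $\alpha\in\{0,\pm\hbar\}$, belong to the spectrum, and with what scheme structure.

The proof compares $I$-functions. Those of $\LL$ are given by the toric mirror theorem \cite{CCIT1}, which Jiang and Tseng \cite{JT} have already used to present the quantum cohomology of hypertoric stacks over the Novikov ring. Those of $X$ are given by quasimap theory \cite{CK, Webb1, Webb2, YZ}. The main point is that the classical map $\iota$ is well defined and takes one to the other. To construct it we use the function $\langle\mu(m),\xi\rangle$ on $M\oplus\g$. The idea comes from dimensional reduction \cite{Davison}, and $\iota$ is an abelianized form of the specialization map from critical cohomology used in \cite{COZZ}.

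\vspace{4mm}

\noindent
Section \ref{secreview} fixes conventions and recalls how $I$-functions produce ring homomorphisms. The abelian theory is set up in section \ref{secabelian}. We construct $\iota$ in section \ref{seciota} and compute the $I$-functions of $X$ in section \ref{secquasimaps}. Both theorems are proved in section \ref{secproof}, and section \ref{secquiver} applies them to quiver varieties.

\section{Quantum cohomology and $I$-functions}
\label{secreview}

\subsection{Basic setting}
\label{secbasic}
Cohomology has complex coefficients and is graded by half the usual degree. We identify a weight with its equivariant Chern class, and write $\eu(V)$ for the product of the weights of a representation $V$. For $\beta\in\lt_\Q$, let $V_{\beta\ge0}$ and $V_{\beta<0}$ be the sums of the weight spaces on which $\beta$ is nonnegative and negative respectively. Let $P_\beta$ be the parabolic subgroup with Lie algebra $\g_{\beta\ge0}$, and $W_\beta$ the stabilizer of $\beta$ in $W$. We put $r=\dim T$ and $\rho=\frac12\sum_{\alpha>0}\alpha$.

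A vector $v$ is unstable if $\lim_{t\to0}\lambda(t)v$ exists for some cocharacter $\lambda$ with $\theta(\lambda)<0$. By Kempf's theorem \cite{Kempf, Hoskins}, an unstable $v$ determines a parabolic subgroup $P(v)$ which contains the stabilizer of $v$, and each maximal torus of $P(v)$ contains such a $\lambda$ with $P_\lambda=P(v)$.

The Novikov ring $\Lambda$ consists of series $\sum c_\beta q^\beta$ having finitely many terms with $\theta(\beta)$ below any given bound. Here $\beta$ runs over rational linear forms on the character lattice of the group by which we divide. All our spaces are projective over affine varieties, so evaluation maps are proper. The quantum product $*$ and the operators $\sS$ below are defined by pushing forward along these maps, and therefore exist without inverting equivariant parameters. They are homogeneous for $\deg q=0$ and $\deg z=1$. All series in $z$ are expanded at $z=\infty$.

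For $k\in\Q$ we set
\[
[y]_k=\frac{\prod_{j\le0,\ j-k\in\Z}(y+jz)}{\prod_{j\le k,\ j-k\in\Z}(y+jz)}.
\]
Directly from the definition,
\begin{equation}
\label{brackets}
[y]_{k-1}=(y+kz)[y]_k\quad(k\in\Q),\qquad
\frac{y}{[y]_k}=(-1)^k(y+kz)[-y]_{-k}\quad(k\in\Z).
\end{equation}

\subsection{Admissible families}
Let $\mathcal B$ be a commutative algebra over a subring of $\Lambda$, and let $F\mapsto I_F$ be a linear map from $\mathcal B$ to cohomology-valued series in $q$ and $z$.

\begin{definition}
The family $I_F$ is \emph{admissible}, with operator $\sS=1+O(1/z)$, if $\widehat F(z):=\sS^{-1}I_F$ contains no negative powers of $z$, and $F\mapsto\widehat F(0)$ is a unital ring homomorphism to quantum cohomology.
\end{definition}

For an admissible family and a class $\gamma$ independent of $z$,
\begin{equation}
\label{leading}
I_F=\gamma+O(1/z)\quad\Longrightarrow\quad\widehat F(z)=\gamma .
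\end{equation}
The usual way to obtain such a family is the following. Take a spanning set $\{F_j\}$ of $\mathcal B$, put $\bt=\sum t_jF_j$ with finitely many formal variables at a time, and let $\mathbb I(\bt)=\sum_{k\ge0}I_{\bt^k}/(k!\,z^k)$.

\begin{lemma}
\label{birkhoff}
Suppose that $\mathbb I(\bt)=\sS_\bt Y_\bt$, where $\sS_\bt=1+O(1/z)$ and $Y_\bt$ has no negative powers of $z$. Suppose that $z\partial_j\sS_\bt=\sS_\bt C_j(\bt)$, where $C_j$ is independent of $z$ and $C_j(0)$ is quantum multiplication by a class $\gamma_j$. If $I_1=1+O(1/z)$, then the family is admissible with operator $\sS_0$.
\end{lemma}

\begin{proof}
The series $Y_0=\sS_0^{-1}I_1$ is $1+O(1/z)$ and has no negative powers, so $Y_0=1$. Applying $z\partial_j$ and $z\partial_j\,z\partial_k$ to $\mathbb I$ at $\bt=0$ gives $I_{F_j}$ and $I_{F_jF_k}$. Hence $\sS_0^{-1}I_{F_j}$ and $\sS_0^{-1}I_{F_jF_k}$ have no negative powers, and their constant terms are $\gamma_j$ and $\gamma_j*\gamma_k$.
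\end{proof}

\section{Lawrence toric orbifolds}
\label{secabelian}

\noindent
The enlarged arrangement need not be unimodular, and its new hyperplanes carry a different value of $\hbar$. We therefore need the abelian presentation in more generality than in \cite{MS}. Over the Novikov ring it is essentially the one in \cite{JT}. We prove it here in a form which can be specialized at numerical values of $q$.

\subsection{Definitions}
Let $K\le T^n=(\C^*)^n$ be a subtorus, acting on $T^*\C^n$, and let $a_i$ be the image of the $i$-th basis vector in $\Q^n/\lk_\Q$. A set of indices is \emph{independent} if the corresponding $a_i$ are linearly independent. A minimal dependent set $S$ is the support of a primitive vector $\beta_S\in\lk\cap\Z^n$, unique up to sign. Let $\theta$ be a character of $K$ vanishing on no $\beta_S$, and fix signs so that $\theta(\beta_S)>0$. The $\beta_S$ are the circuits in the sense of the introduction, and we call $S$ a circuit as well. The signs of the entries of $\beta_S$ split $S$ as $S^+\sqcup S^-$. Put
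\[
q^S=(-1)^{\sum_i\beta_{S,i}}q^{\beta_S},\qquad
\cO=\C[q^\beta:\beta\in\lk_\Q]\big[(1-q^S)^{-1}:S\text{ a circuit}\big]\subset\Lambda .
\]

The \emph{Lawrence toric orbifold} is $\LL=[(T^*\C^n)^{ss}/K]$; see \cite{HS}. It carries an action of $\widehat T=T^{2n}/K$. Let $u_i$ and $v_i$ be the weights of $T^{2n}$ on $\C^n$ and on the cotangent fiber. The subring $H^\bullet_{\widehat T}(pt)\subset\C[u,v]$ is generated by the elements $\hbar_i=u_i+v_i$ and $\sum_i\ell(a_i)u_i$, where $\ell$ runs over linear forms. Let $\mathfrak m$ be its augmentation ideal.

\subsection{Cohomology}
\label{secfractional}
The equivariant Chen--Ruan cohomology of $\LL$ is
\[
H=\bigoplus_{g\in K}H^\bullet_{T^{2n}}\big(((T^*\C^n)^g)^{ss}\big),
\]
a free module of finite rank over $H^\bullet_{\widehat T}(pt)$. Write $\one_g$ for the unit of the summand indexed by $g$, which is zero if $g$ fixes no semistable point.

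\begin{definition}
A \emph{fractional monomial} is an expression $F=u^\lambda v^{\lambda'}$ with $\lambda,\lambda'\in\Q^n_{\ge0}$, such that $m=\lambda+\lambda'$ is integral and $g=\exp(2\pi i\lambda)$ lies in $K$. Its degree is $\sum m_i$, its support is $\{i:m_i\ne0\}$, and its class is $[F]=u^{\lfloor\lambda\rfloor}v^{\lfloor\lambda'\rfloor}\one_g$. We call $F$ \emph{elementary} if its support is independent and all $m_i\le1$.
\end{definition}

Let $\cF$ be the algebra with basis the fractional monomials. The unstable locus is a union of coordinate subspaces, with classes $\prod_{S^+}u_i\prod_{S^-}v_i$. So the Stanley--Reisner description of $H$ \cite{BCS, CCIT2} reads as follows. The map $F\mapsto[F]$ is a graded surjection of $\C[u,v]$-modules $\cF\to H$. Its kernel is spanned by the monomials for which some circuit $S$ has $\lambda_i>0$ on $S^+$ and $\lambda'_i>0$ on $S^-$. The remaining monomials are called \emph{standard}.

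Define $R$ to be the quotient of $\cO\otimes\cF$ by the relations
\begin{equation}
\label{fractional}
u^{\lambda+\beta}v^{\lambda'-\beta}=q^\beta u^\lambda v^{\lambda'},\qquad\beta\in\lk_\Q ,
\end{equation}
imposed whenever both monomials have nonnegative exponents. The monomials related to a given one are the rational points of a polytope. The vertex minimizing $\theta$ is standard, so standard monomials span $R$ over $\cO$.

In the unimodular case the vertices of these polytopes are integral, and any two integral points are joined by steps $\pm\beta_S$ inside the polytope \cite[Chapter 8]{Sturmfels}. In that case $R$ is the quotient of $\cO[u,v]$ by the relations
\begin{equation}
\label{binomial}
\prod_{S^+}u_i\prod_{S^-}v_i=q^{\beta_S}\prod_{S^+}v_i\prod_{S^-}u_i .
\end{equation}

\subsection{Quantum cohomology}
For the rest of this section, assume that every circuit has at least two elements. For $F=u^\lambda v^{\lambda'}$ put
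\[
I_F=\sum_{\beta\in\lk_\Q}q^\beta\prod_{i=1}^n[u_i]_{\beta_i-\lambda_i}[v_i]_{-\beta_i-\lambda'_i}\ \one_{\exp2\pi i(\lambda-\beta)} .
\]
A change of summation index shows that $F\mapsto I_F$ respects (\ref{fractional}), so it is defined on $R$.

\begin{theorem}
\label{thmabelian}
The family $I_F$ is admissible. The quantum product of $\LL$ is defined over $\cO$, and $\kappa_\LL:F\mapsto\widehat F(0)$ is an isomorphism $R\to(\cO\otimes H,*)$ of algebras over $\cO\otimes H^\bullet_{\widehat T}(pt)$. It sends each elementary monomial $F$ to $[F]$.
\end{theorem}

The proof uses two lemmas.

\begin{lemma}
\label{nocorrection}
If $F$ is elementary, then $I_F=[F]+O(1/z)$. Moreover $I_1=1+O(1/z^2)$.
\end{lemma}

\begin{proof}
The degree of $[y]_k$ in $z$ is $-k-1$ if $k$ is a negative integer, and $-\lceil k\rceil$ otherwise. Hence the $i$-th factor in $I_F$ has degree $0$ when $m_i=1$. When $m_i=0$, it has degree $-1$ if $\beta_i\ne0$ and degree $0$ if $\beta_i=0$. The support of a nonzero $\beta$ contains a circuit. It is therefore not contained in the support of $F$, and has at least two elements. The term $\beta=0$ is $[F]$.
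\end{proof}

\begin{lemma}
\label{flow}
A monomial whose support contains a circuit vanishes in $R/(\hbar_1,\dots,\hbar_n)$.
\end{lemma}

\begin{proof}
Let $F=u^\lambda v^{m-\lambda}$ with $m_i\ge1$ on $S$, and write $\beta=\beta_S$. For $s\in\Q$, choose $k\in\Z^S$ such that $0\le\lambda_i+s\beta_i-k_i\le m_i$ on $S$, and put
\[
\Phi(s)=(-1)^{\sum k_i}\,q^{-s\beta}\,u^{\lambda+s\beta-k}v^{m-\lambda-s\beta+k}.
\]
In the quotient $v_i=-u_i$, so $\Phi(s)$ does not depend on $k$. Divide $[0,1]$ into finitely many closed intervals with rational endpoints, on each of which a single $k$ can be used. By (\ref{fractional}), $\Phi$ is constant on each interval. Taking $k=0$ at $s=0$ and $k=\beta$ at $s=1$, we find $F=F/q^S$. Since $1-q^S$ is invertible, $F=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmabelian}]
Standard monomials correspond to the lattice points in the support of the fan of $\LL$. If $\bt$ is a combination of them, $z\mathbb I(\bt)$ is the extended $I$-function of $\LL$. The mirror theorem \cite[Theorem 31]{CCIT1} places it on the Givental cone. Explicitly (see \cite{CCIT2}), this means that $\mathbb I(\bt)=\sS(\tau(\bt))Y_\bt$ for a class $\tau(\bt)$ and a series $Y_\bt$ without negative powers of $z$. Here $\sS(\tau)=1+O(1/z)$ is the fundamental solution of big quantum cohomology, which satisfies
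\[
z\partial_\gamma\sS(\tau)=\sS(\tau)\circ(\gamma\,*_\tau),\qquad\sS(\tau)1=1+\tau/z+O(1/z^2).
\]
Lemma \ref{nocorrection} gives $Y_0=1$ and $\tau(0)=0$, so Lemma \ref{birkhoff} applies. We obtain a homomorphism $\kappa_\LL:R\to(\Lambda\otimes H,*)$. By (\ref{leading}) it sends elementary monomials to their classes. In particular it fixes $u_i$ and $v_i$, so it is linear over $H^\bullet_{\widehat T}(pt)$.

We claim that the classes of elementary monomials span $H/\mathfrak mH$. There $v_i=-u_i$, so monomials with dependent support vanish. Suppose that $F$ has independent support $I$ and that $m_i\ge2$. Then $[F]=\pm u_i[F']$, where $F'$ also has support $I$. Choose $\ell$ with $\ell(a_i)=1$ and $\ell(a_j)=0$ for $j\in I\setminus i$. Modulo $\mathfrak m$ we have $u_i=-\sum_{j\notin I}\ell(a_j)u_j$. This expresses $[F]$ through monomials of the same degree and larger support, and the claim follows by induction.

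Choose elementary monomials $F_j$ whose classes form a basis of $H/\mathfrak mH$, and hence a basis of $H$ over $H^\bullet_{\widehat T}(pt)$. By Lemma \ref{flow}, the map $\cO\otimes\cF\to R/\mathfrak mR$ factors through $\cO\otimes H/\mathfrak mH$. By induction on degree, the $F_j$ span $R$ over $\cO\otimes H^\bullet_{\widehat T}(pt)$. Thus $\kappa_\LL$ sends a spanning set of $R$ to a basis of $\cO\otimes H$, which proves the remaining assertions.
\end{proof}

Write $\sS_\LL$ for the operator of this family. For a polynomial $F\in\C[u,v]$ we will use the variant
\[
J_F=\sum_{\beta\in\lk_\Q}q^\beta F(u+\beta z,v-\beta z)\prod_i[u_i]_{\beta_i}[v_i]_{-\beta_i}\ \one_{\exp(-2\pi i\beta)},
\]
which is linear over $H^\bullet_{\widehat T}(pt)$. By the first identity in (\ref{brackets}), $J_F=I_{F'}$ for some $F'\in\C[u,v][z]$ with $F'\equiv F$ modulo $z$. Therefore
\begin{equation}
\label{Jpoly}
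\sS_\LL^{-1}J_F\ \text{ is a polynomial in $z$ with constant term }\kappa_\LL(F).
\end{equation}

\section{Abelianization of cohomology}
\label{seciota}

\subsection{The enlarged abelian quotient}
\label{secenlarged}
We return to the setting of the introduction. List the weights of $N$ in pairs $(u_i,v_i)$, $1\le i\le n$, of the form $(\chi,\hbar-\chi)$ or $(\alpha-\hbar,-\alpha-\hbar)$. This identifies $N$ with $T^*\C^n$ and gives a homomorphism $\C[u,v]\to\cP$. By (H1), $T$ acts faithfully on $M$, so it becomes a subtorus $K\le T^n$, and $\theta$ vanishes on no circuit.

We specialize the results of section \ref{secabelian} in two ways. First, we change base along $H^\bullet_{\widehat T}(pt)\to H^\bullet_A(pt)$. This turns $\C[u,v]$ into $\cP$, and $H$ into the free $H^\bullet_A(pt)$-module
\[
H^\bullet_A(\LL)=\bigoplus_{g\in T}H^\bullet_{T\times A}\big((N^g)^{ss}\big),
\]
where semistability refers to $T$. The $A$-fixed locus of $\LL$ need not be proper, but this does no harm, since nothing has been localized. Second, we substitute
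\[
q^\beta\longmapsto e^{2\pi i\rho(\beta)}q^\beta ,
\]
where the right side lies in the Novikov ring of $G$. Then $q^S$ becomes $\epsilon(\beta_S)q^{\beta_S}$. We keep the names $\Lambda$, $\cO$, $R$, $\kappa_\LL$, $\sS_\LL$ and $J$ for the specialized objects.

A regular $q$ is a point of $\cO$, and \emph{we define $R_q$ to be the fiber of $R$ at this point}. In the unimodular case (\ref{binomial}) becomes (\ref{relations}), because the number of roots positive on a circuit $\beta$ has the parity of $2\rho(\beta)$.

It remains to dispose of circuits with one element. Such a circuit $\beta$ pairs nontrivially with a single pair of weights. These are weights of $M$, since $T$ acts faithfully on $M$, so $\beta$ is central. Hence $(G,M)$ is the product of a smaller pair $(G',M')$ and $(\C^*,T^*\C)$. The smaller pair satisfies (H1)--(H3) and has the same $X$, $e$ and $H^\bullet_A(\LL)$. The extra variable $u$ of $\cP$ has $\kappa(u)=0$, and at regular $q$ the relation $u=q^\beta(\hbar-u)$ makes it a multiple of $\hbar$. So $R_q$ and the image of $\cP^W$ in it are also the same, and we take $\kappa_\LL$ from the smaller pair. Both theorems for $(G,M)$ then follow from those for $(G',M')$. \emph{We may thus assume that every circuit has at least two elements.}

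\subsection{A vanishing lemma}
Let $U=M\oplus\g\otimes\hbar^{-1}$ and $Z^{us}=Z\setminus Z^{ss}$. By (H1), every $T$-semistable point of $U$ is $T$-stable. The Hilbert--Mumford criterion then gives the same for $G$. The next lemma uses no other consequence of (H1)--(H3).

\begin{lemma}
\label{vanishing}
If $f\in\cP^W$ restricts to zero in $H^\bullet_{G\times A}(M\setminus Z^{us})$, then $\Delta f$ restricts to zero in $H^\bullet_{T\times A}(N^{ss})$.
\end{lemma}

\begin{proof}
We first show that $f$ vanishes in $H^\bullet_{G\times A}(U^{ss})$, where $U^{ss}$ is the $G$-semistable locus. Consider the $G\times A$-invariant function
\[
\varphi:U^{ss}\to\C,\qquad\varphi(m,\xi)=\langle\mu(m),\xi\rangle,
\]
and the closed subset $D=(Z^{us}\times\g)\cap U^{ss}$ of $\varphi^{-1}(0)$.

There are no critical points of $\varphi$ on $D$. Indeed, at such a point $m$ is unstable and $\xi\cdot m=0$. Thus $\xi$ lies in the Lie algebra of $P(m)=P_\lambda$, where $\lambda$ destabilizes $m$. Then $\lambda$ also destabilizes $(m,\xi)$, a contradiction.

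By hypothesis, $f$ lifts to a class on $U^{ss}$ with supports in $D$. Near $D$ the hypersurface $\varphi^{-1}(0)$ is smooth. By excision and the Thom isomorphism, the lift is pushed forward from a class on $\varphi^{-1}(0)$ with supports in $D$. Restricting back to $\varphi^{-1}(0)$ multiplies that class by the Euler class of the normal bundle, which is equivariantly trivial. Hence $f$ vanishes on $\varphi^{-1}(0)$.

The quotient $U^{ss}/G$ is projective over $\operatorname{Spec}\C[U]^G$, and dilation of $U$ contracts the base to its vertex. So restriction to the fiber over the vertex is an isomorphism on cohomology, and hence also on $A$-equivariant cohomology. This fiber lies in $\varphi^{-1}(0)/G$. As stabilizers are finite, we conclude that $f$ vanishes in $H^\bullet_{G\times A}(U^{ss})$.

We now pass from $G$ to $T$ as in \cite{ES}. Each Kempf--Ness stratum of $U\setminus U^{ss}$ is the isomorphic image of an open subset of some $G\times_{P_\lambda}U_{\lambda\ge0}$ with $\theta(\lambda)<0$, whose complement maps to deeper strata. The equivariant cohomology of the stratum is a quotient of $\cP^{W_\lambda}$ \cite{Kirwan, Hoskins}. Removing the strata one at a time, we write $f$ as a sum of classes pushed forward from the spaces $G\times_{P_\lambda}U_{\lambda\ge0}$. These classes are
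\[
\sum_{w\in W/W_\lambda}w\left(\frac{h\,\eu(U_{\lambda<0})}{\eu(\g_{\lambda<0})}\right),\qquad h\in\cP^{W_\lambda}.
\]
Each denominator divides $\Delta$. So $\Delta f$ lies in the ideal of $\cP$ generated by the elements $\eu(U_{\lambda<0})=\eu(N_{\lambda<0})$ with $\theta(\lambda)<0$. These are the classes of the $T$-unstable subspaces $N_{\lambda\ge0}$, and they vanish on $N^{ss}$.
\end{proof}

\subsection{The map $\iota$}
Put $H_Z=H^\bullet_{G\times A}(M,M\setminus Z)$, and let $p:H_Z\to\cP^W$ forget supports. Since $G$ acts freely on $Z^{ss}$, the map $\mu$ is a submersion there. Restriction to $M^{ss}$ and the Thom isomorphism thus give a map $\gamma\mapsto\gamma|_X$ from $H_Z$ to $H^\bullet_A(X)$.

\begin{proposition}
\label{propiota}
The map $\iota(\kappa(f))=[ef]$ is well defined and injective, and
\begin{equation}
\label{iotaformula}
\hbar^r\,\iota(\gamma|_X)=[\Delta\,p(\gamma)]\qquad\text{for all }\gamma\in H_Z .
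\end{equation}
\end{proposition}

\begin{proof}
Let $\gamma_0\in H_Z$ be the localized Euler class of the section $\mu$ of $\g^*\otimes\hbar$. Then $\gamma_0|_X=1$ and $\Delta\,p(\gamma_0)=\hbar^re$. Given $\gamma\in H_Z$, use (H3) to write $\gamma|_X=\kappa(f)$. The class $\gamma-f\gamma_0$ restricts to zero on $M^{ss}$, so it lifts to a class with supports in $Z^{us}$. Lemma \ref{vanishing} gives
\[
[\Delta\,p(\gamma)]=\hbar^r[ef].
\]
There is no $\hbar$-torsion in $H^\bullet_A(\LL)$, so the case $\gamma=0$ shows that $\iota$ is well defined. The general case is (\ref{iotaformula}).

Injectivity follows by the argument of \cite{HP}. Suppose that $[ef]=0$. Restrict to the $G$-semistable locus $M^{ss}\subset N^{ss}$, and integrate over the flag variety, on which $\Delta$ has integral $\pm|W|$. We find that $f\,p(\gamma_0)=0$ on the orbifold $M^{ss}/G$. This class is the pushforward of $\kappa(f)$ from $X$. Both spaces have proper $A$-fixed loci, so the projection formula gives $\int_X\kappa(f)\kappa(h)=0$ for all $h\in\cP^W$. Since $X$ is smooth and projective over a cone, $H^\bullet_A(X)$ is free and the Poincar\'e pairing is nondegenerate. By (H3), $\kappa(f)=0$.
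\end{proof}

\section{Quasimaps}
\label{secquasimaps}

\subsection{Results from quasimap theory}
\label{secquoted}
By (H2), $Z$ is a complete intersection, so the theory of \cite{CKM} applies to $X=Z\quot G$. Consider the quasimaps $\mathbb P^1\to[Z/G]$ which are fixed by rotation and have no base point except $0$. For $f\in\cP^W$, evaluate $f$ at $0$, cap with the virtual class of this locus, divide by the Euler class of its virtual normal bundle, and push forward to $X$ by evaluation at $\infty$. Let $I^X_f$ be the sum of these classes over all degrees $\beta$, weighted by $q^\beta$. We use three results.

\subsubsection{Fixed loci}
\label{secfixed}
By \cite{Webb1, Webb2}, the locus just described is the disjoint union of the spaces $(Z^{ss}\cap M_{\beta\ge0})/P_\beta$, where $\beta$ runs over cocharacters of $T$ modulo $W$. A point $m$ corresponds to the quasimap $t\mapsto\beta(t)m$, and evaluation at $\infty$ is the natural map to $X$. The virtual class is the localized Euler class of $\mu:M_{\beta\ge0}\to\g^*_{\beta\ge0}\otimes\hbar$. The virtual normal bundle is the moving part of the cohomology on $\mathbb P^1$ of the bundle associated with $M-\g-\g^*\otimes\hbar$. The insertion $f$ restricts to $f^\beta$, where $f\mapsto f^\beta$ is the homomorphism $\cP\to\cP[z]$ sending each linear form $y$ to $y+y(\beta)z$.

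\subsubsection{Light markings}
\label{seclight}
Let $Q_{m|k}(\beta)$ be the space of genus zero $(0+)$-stable quasimaps with $m$ ordinary markings and $k$ markings of infinitesimal weight \cite{CK}. Elements of $\cP^W$ can be inserted at the light markings, and the virtual classes satisfy the usual splitting formula at nodes. For $\bt\in\cP^W$, set
\[
\sS_\bt\gamma=\gamma+\sum_{(\beta,k)\ne0}\frac{q^\beta}{k!}\,
\ev_{1*}\left(\frac{\ev_2^*\gamma\ \prod_{j=1}^k\widehat{\ev}_j^{\,*}\bt}{z-\psi_1}\cap[Q_{2|k}(\beta)]^{vir}\right).
\]
The series $\mathbb I(\bt)$ formed from the $I^X_f$ is the big $I$-function of Ciocan-Fontanine and Kim. They prove that $\sS_\bt^{-1}\mathbb I(\bt)$ has no negative powers of $z$ \cite[\S4]{CK}.

\subsubsection{Wall-crossing}
\label{secwall}
Let $\nu(z)$ be the part of $zI^X_1-z$ with nonnegative powers of $z$. Y.~Zhou \cite[\S1.11]{YZ} proves that the genus zero descendant potential of $(0+)$-stable quasimaps is the Gromov--Witten potential with its argument shifted by $\nu(-z)$, up to constant and linear terms. The spaces and maps in his proof are all $A$-equivariant, and we use the equivariant form of the statement.

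\subsection{Computation of the $I$-functions}
\label{seccompute}
The constructions in this subsection do not use (H1)--(H3). For $\beta\in\lt_\Q$ set
\[
c_\beta=e^{2\pi i\rho(\beta)}\ e^\beta\prod_{y}[y]_{y(\beta)},
\]
where $e^\beta$ is the shift of the polynomial $e$, and $y$ runs over the weights of $N$. By the definition of $J$,
\begin{equation}
\label{Jef}
J_{ef}=\sum_{\beta\in\lt_\Q}q^\beta f^\beta c_\beta\ \one_{\exp(-2\pi i\beta)} .
\end{equation}

Now suppose that all weights and roots are integral on $\beta$. Write $[y]'_k=[y]_k$ for $k\ge0$ and $[y]'_k=[y]_k/y$ for $k<0$. This is the inverse Euler class of the moving part of the cohomology of a line bundle of degree $k$ with weight $y$ at $\infty$. So the inverse Euler class of the virtual normal bundle in \ref{secfixed} is
\[
n_\beta=\prod_\chi[\chi]'_{\chi(\beta)}\Big/\prod_\alpha[\alpha]'_{\alpha(\beta)}[\hbar+\alpha]'_{\alpha(\beta)}\ \in\ \cP^{W_\beta}((1/z)).
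\]
Let $\pi:G\times_{P_\beta}M_{\beta\ge0}\to M$ be the natural proper map. The moment map gives a section of the bundle with fiber $\g^*_{\beta\ge0}\otimes\hbar$ on its source, with zero locus $\pi^{-1}(Z)$. Let $\varepsilon_\beta$ be its localized Euler class. For $h\in\cP^{W_\beta}((1/z))$ define
\[
\gamma_\beta(h)=\pi_*(h\,n_\beta\,\varepsilon_\beta)\in H_Z((1/z)).
\]

\begin{lemma}
\label{pushforward}
We have $\Delta\,p(\gamma_\beta(h))=\hbar^r\sum_{w\in W/W_\beta}w(h)\,c_{w\beta}$. If $\beta\ne0$, then $\gamma_\beta(h)$ is divisible by $\hbar$.
\end{lemma}

\begin{proof}
Localization on $G/P_\beta$ gives $p(\gamma_\beta(h))=\sum_ww(h\,\Xi_\beta)$, where
\[
\Xi_\beta=n_\beta\,\frac{\eu(M_{\beta<0})\,\eu(\g^*_{\beta\ge0}\otimes\hbar)}{\eu(\g_{\beta<0})}
=\hbar^r\prod_\chi[\chi]_{\chi(\beta)}\prod_\alpha\frac{\hbar+\alpha}{[\alpha]_{\alpha(\beta)}[\hbar+\alpha]_{\alpha(\beta)}} .
\]
Note that $w(\Xi_\beta)=\Xi_{w\beta}$. With $k=\alpha(\beta)$, the second identity in (\ref{brackets}) gives
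\[
\frac{\alpha}{[\alpha]_k[-\alpha]_{-k}}=(-1)^k(\alpha+kz),\qquad
\frac{\hbar+\alpha}{[\hbar+\alpha]_k}=(-1)^k(\hbar+\alpha+kz)\,[-\alpha-\hbar]_{-k}.
\]
Multiply the first equation over the positive roots and the second over all roots. The signs multiply to $e^{2\pi i\rho(\beta)}$, and the $-\alpha-\hbar$ are the weights of $N/M$. Hence $\Delta\,\Xi_\beta=\hbar^rc_\beta$. Applying this to each $w\beta$ proves the formula.

Evaluation at $\beta$ is a $P_\beta$-invariant linear form on $\g^*_{\beta\ge0}$, and it is nonzero if $\beta\ne0$. It vanishes on $\mu(M_{\beta\ge0})$, because $\langle\mu(m),\beta\rangle$ is proportional to the symplectic pairing of $\beta\cdot m\in M_{\beta>0}$ with $m\in M_{\beta\ge0}$. So our section lies in a subbundle whose quotient is a trivial line bundle of weight $\hbar$, and $\hbar$ divides $\varepsilon_\beta$.
\end{proof}

\subsection{The quantum Kirwan map}
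By \ref{secfixed}, summing over cocharacters modulo $W$,
\begin{equation}
\label{IX}
I^X_f=\sum_\beta q^\beta\,\gamma_\beta(f^\beta)|_X .
\end{equation}
The classes $\widehat f(0)$ in the next proposition are the cohomological counterparts of the quantum tautological classes of \cite{PSZ}.

\begin{proposition}
\label{propkirwan}
The family $I^X_f$ is admissible for the Gromov--Witten quantum product of $X$, with operator $\sS_X=\sS_0$. Moreover $\widehat f(z)\equiv\kappa(f)$ modulo $\hbar$.
\end{proposition}

\begin{proof}
By Lemma \ref{pushforward}, $I^X_f\equiv\kappa(f)$ modulo $\hbar$. The series $I^X_1$ is homogeneous of degree zero, and $X$ is connected by (H3). Hence
\[
I^X_1=1+\hbar\,b(q)/z+O(1/z^2)
\]
for a scalar series $b$. The shift in \ref{secwall} is therefore a multiple of the unit class. By the string equation it does not affect primary three-point invariants, so $*$ is also the product defined by the spaces $Q_{3|0}(\beta)$.

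Let $C_f(\bt)$ be the operator defined by the spaces $Q_{2|k+1}(\beta)$, with $f$ at one light marking, $\bt$ at the others, and no $\psi$ class. The class $\psi_1$ equals the divisor of curves on which a node separates the first marking from the second marking and from the marking carrying $f$. The splitting formula then gives $z\partial_f\sS_\bt=\sS_\bt C_f(\bt)$.

Next, pull back two boundary points along the map $Q_{3|1}(\beta)\to\overline{\mathcal M}_{0,4}$. The splitting formula gives $C_f(0)\gamma*\gamma'=\gamma*C_f(0)\gamma'$, so $C_f(0)$ is quantum multiplication by $C_f(0)1$. Admissibility now follows from \ref{seclight} and Lemma \ref{birkhoff}. The last assertion is (\ref{leading}) applied modulo $\hbar$.
\end{proof}

\section{Generators and relations for the quantum cohomology of a hyperk\"ahler quotient}
\label{secproof}

\noindent
Theorems \ref{thmmain} and \ref{thmiota} will follow from a comparison of the two families of $I$-functions.

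\begin{lemma}
\label{comparison}
For all $f\in\cP^W$ we have $\iota(I^X_f)=J_{ef}$.
\end{lemma}

\begin{proof}
Combining (\ref{iotaformula}), (\ref{IX}) and Lemma \ref{pushforward}, and cancelling $\hbar^r$, we see that $\iota(I^X_f)$ is the sum of the terms of (\ref{Jef}) with integral $\beta$. We must show that, for each $g\ne1$, the terms with $\exp(-2\pi i\beta)=g$ sum to zero.

Let $G_g$ be the identity component of the centralizer of $g$. It has maximal torus $T$ and acts on the symplectic space $M^g$, where the zero set of its moment map is $Z\cap M^g$. Write $W_g$, $\rho_g$, $\Delta_g$, $e_g$ and $c^g_\beta$ for the objects attached to $(G_g,M^g)$. Its enlarged representation is $N^g$. If $\exp(-2\pi i\beta)=g$, then all its weights and roots are integral on $\beta$, and
\[
f^\beta c_\beta=h_\beta\,c^g_\beta,\qquad
h_\beta=e^{2\pi i(\rho-\rho_g)(\beta)}\,(fe/e_g)^\beta\prod_{y\text{ in }N/N^g}[y]_{y(\beta)} .
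\]
The polynomial $fe/e_g$ is $W_g$-invariant. For $w\in W_g$, the vector $w\beta-\beta$ lies in the coroot lattice of $G_g$, on which $\rho$ and $\rho_g$ are integral. Hence $w(h_\beta)=h_{w\beta}$. By Lemma \ref{pushforward} for $(G_g,M^g)$, the sum of $f^\beta c_\beta$ over a $W_g$-orbit has the form $\hbar^{-r}\Delta_g\,p(\gamma)$, where $\gamma$ is supported on $Z\cap M^g$.

Every point $m\in Z\cap M^g$ is $G_g$-unstable. Indeed, it is $G$-unstable, because $G$ acts freely on $Z^{ss}$. The semisimple element $g$ lies in $P(m)$, hence in a maximal torus of $P(m)$. That torus is contained in $G_g$ and contains a cocharacter destabilizing $m$.

Lemma \ref{vanishing} applies to $(G_g,M^g)$, since $U^g\subset U$. It shows that $\Delta_g\,p(\gamma)$ vanishes on $(N^g)^{ss}$. As there is no $\hbar$-torsion, each orbit contributes zero.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmmain} and \ref{thmiota}]
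Choose homogeneous $f_j\in\cP^W$ such that the $\kappa(f_j)$ form a basis of $H^\bullet_A(X)$ over $H^\bullet_A(pt)$. The class $\widehat{f_j}(z)$ is homogeneous of the same degree as $f_j$, and is congruent to $\kappa(f_j)$ modulo $\hbar$. So the matrix expressing the $\widehat{f_j}(z)$ in this basis is polynomial in $z$, and is unitriangular when the basis is ordered by degree.

Consider the operator
\[
\Psi=\sS_\LL^{-1}\circ\iota\circ\sS_X=\iota+O(1/z).
\]
By Lemma \ref{comparison}, $\Psi\widehat f(z)=\sS_\LL^{-1}J_{ef}$, which is a polynomial in $z$ by (\ref{Jpoly}). Inverting the unitriangular matrix, we find that each $\Psi\kappa(f_j)$ is a polynomial in $z$. Hence $\Psi=\iota$. Setting $z=0$ in (\ref{Jpoly}) now gives
\begin{equation}
\label{key}
\iota\big(\widehat f(0)\big)=\kappa_\LL(ef).
\end{equation}

The right side of (\ref{key}) has coefficients in $\cO$, by Theorem \ref{thmabelian}. Since $\iota$ is injective and independent of $q$, the class $\widehat f(0)$ has coefficients in $\cO$ too. By unitriangularity, the $\widehat{f_j}(0)$ form a basis of $\cO\otimes H^\bullet_A(X)$ over $\cO\otimes H^\bullet_A(pt)$. This module is thus the image of $\cO\otimes\cP^W$ under the ring homomorphism $f\mapsto\widehat f(0)$, and so it is closed under $*$. The structure constants therefore lie in $\cO$. They involve only integral powers of $q$, so they are rational functions without poles at regular $q$.

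Specialize at a regular $q$, and let $\kappa_q(f)$ be the value of $\widehat f(0)$. This is a surjective homomorphism $\cP^W\to QH^\bullet_A(X)_q$, congruent to $\kappa$ modulo $\hbar$. Equation (\ref{key}) and Proposition \ref{propiota} give Theorem \ref{thmiota}. Since $\iota$ is injective and $\kappa_\LL:R_q\to H^\bullet_A(\LL)$ is bijective, $\kappa_q(f)=0$ exactly when $ef=0$ in $R_q$. This is Theorem \ref{thmmain}.
\end{proof}

\begin{remark}
Flatness of $\mu$ was used only in order to quote the results of \ref{secquoted}. We have not treated nonabelian quotients with finite stabilizers.
\end{remark}

\section{Quiver varieties}
\label{secquiver}

\subsection{The hypotheses}
Let $X$ be a nonempty smooth Nakajima variety with generic stability, attached to any finite quiver, possibly with loops. Here $G=\prod_iGL(\mathsf v_i)$. We take $A$ to be the torus which rescales the framings, the edges and the symplectic form. Let $x_a$ be the standard coordinates on $\lt$, that is, the Chern roots of the tautological bundles.

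The weights and roots restrict to $\lt$ as $0$, $\pm x_a$ or $x_a-x_b$. Such a system is unimodular, and each circuit is $\pm\beta_I$, where $\beta_I$ is the indicator vector of a nonempty set $I$ of Chern roots. So (H1) holds if $\theta\cdot\mathsf v'\ne0$ for all $0<\mathsf v'\le\mathsf v$. This can be arranged by moving $\theta$ within its chamber. Hypothesis (H3) is the theorem of McGerty and Nevins \cite{MN}.

Hypothesis (H2) depends on how $X$ is written as a quotient. Regard the framing as an extra vertex of dimension one \cite{CB}. Unless $X$ is a point, the reflection isomorphisms \cite{Maffei} allow us to move the resulting dimension vector into the fundamental region. They preserve indivisibility, and the moment map of an indivisible vector in the fundamental region is flat \cite{Su} (see also \cite[\S\S8--9]{CB}). Every quiver variety therefore has a description to which the following applies.

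\subsection{The presentation}

\begin{corollary}
\label{corquiver}
Let $X$ be a quiver variety as above, with flat moment map, and let $q$ be regular. Let $R_q$ be the quotient of $\cP$ by the relations
\begin{equation}
\label{quiverrelations}
\prod_{\chi(\beta_I)=1}\chi\ \prod_{(a,b)}(x_a-x_b-\hbar)
=q^{\beta_I}\prod_{\chi(\beta_I)=1}(\hbar-\chi)\ \prod_{(a,b)}(x_a-x_b+\hbar),
\end{equation}
where $I$ runs over nonempty sets of Chern roots, and $(a,b)$ over pairs at a common vertex with $a\in I$ and $b\notin I$. Then
\[
QH^\bullet_A(X)_q\cong R_q^W/\operatorname{Ann}(e).
\]
For any values of the equivariant parameters, the open subscheme $e\ne0$ of the spectrum is the quotient by $W$ of the scheme of solutions of \textup{(\ref{quiverrelations})} with $e\ne0$.
\end{corollary}

\begin{proof}
Each relation (\ref{quiverrelations}) is an instance of (\ref{fractional}), and those for circuits are among them. So $R_q$ is the ring defined earlier. The group $W$ permutes the relations, and averaging shows that $\cP^W\to R_q^W$ is surjective. Theorem \ref{thmmain} now gives the isomorphism. Inverting the invariant element $\Delta e$ kills $\operatorname{Ann}(e)$. Both this localization and the formation of $W$-invariants commute with specializing the equivariant parameters.
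\end{proof}

\begin{example}
Let $X$ be the Hilbert scheme of two points in $\C^2$. Put $\hbar=t_1+t_2$ and $y=x_1-x_2$, and absorb the framing parameter into the $x_a$. Then $e=y(\hbar^2-y^2)$, and $q$ is regular when $q^2\ne1$. There are three relations:
\begin{gather*}
x_1(t_1+y)(t_2+y)(y-\hbar)=q\,(\hbar-x_1)(t_1-y)(t_2-y)(y+\hbar),\\
x_1x_2=q^2(\hbar-x_1)(\hbar-x_2),
\end{gather*}
and the image of the first under $x_1\leftrightarrow x_2$. Set
\[
D=x_1+x_2-\frac{2q\hbar}{1+q},\qquad f=D^2+\hbar\,\frac{1+q}{1-q}\,D+t_1t_2 .
\]
The second relation shows that $\hbar^2-y^2$ is a multiple of $x_1+x_2-\hbar$ in $R_q$. Using it, the difference of the other two becomes $(1+q)\,y\,(x_1+x_2-\hbar)f=0$. Hence $ef=0$ in $R_q$, and $f=0$ in quantum cohomology. This agrees with the formula of Okounkov and Pandharipande \cite{OP}.
\end{example}

\end{document}
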